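\documentclass[10pt,a4paper]{article}
\usepackage[english]{babel}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\newcommand{\E}{\mathbb E}
\newcommand{\meas}{\operatorname{meas}}

\title{A Central Limit Theorem for Prime Geodesics in Short Intervals\\ on the Modular Surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the weighted number of closed geodesics on the modular surface with norm in $(x,x+h]$, where $x$ is random in $[X,2X]$.
For $h/\sqrt X\to\infty$ and $h\le X^{7/12-\eta}$, we prove unconditionally that this count is asymptotically normal with variance $xV(h/\sqrt X)$,
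where $V(H)\asymp\log H$ is an explicit sum of squares of Kloosterman sums.
The proof approximates the count by a trigonometric polynomial with rational frequencies and decomposes this polynomial into martingale differences, so that only second and fourth moments are needed.
\end{abstract}

\section{Introduction}

The fluctuations of the primes in short intervals are understood only conditionally.
Goldston--Montgomery~\cite{GM} obtained their variance from the Riemann and pair correlation hypotheses, and Montgomery--Soundararajan~\cite{MS} obtained a normal law from a uniform Hardy--Littlewood conjecture.
Rudnick~\cite{R26} took up the corresponding problem for closed geodesics and computed the variance for random hyperbolic surfaces of large genus.
Leung~\cite{Leung} proved a central limit theorem in that model.

On the modular surface, Bykovskii~\cite{Byk} showed that the weighted count of norms in $(x,x+h]$ is asymptotic to $h$ for $x^{1/2+\varepsilon}\le h\le x$.
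Soundararajan--Young~\cite{SY} and Acosta Reche~\cite{AR} gave pointwise bounds for the error, and Balog--Bir\'o--Harcos--Maga~\cite{BBHM} bounded its mean square by $x^{3/4+\varepsilon}h^{1/2}$.

Bogomolny--Leyvraz--Schmit~\cite{BLS} expressed the Fourier coefficients of the multiplicities in the modular length spectrum through Kloosterman sums.
Peter~\cite{Peter} proved that the normalized multiplicities are limit periodic in mean square, which describes intervals containing a bounded number of traces.
To our knowledge, neither the order of the variance nor the limit law was known when the number of traces tends to infinity.
We determine both, in a range where this number may be a power of $x$.

Let $\gamma$ run over the hyperbolic conjugacy classes of $\mathrm{PSL}_2(\mathbb Z)$, let $\mathrm N\gamma$ be the norm of $\gamma$, and let $\gamma_0$ be the underlying primitive class. Put
\[
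\Psi(x)=\sum_{\mathrm N\gamma\le x}\log\mathrm N\gamma_0,
\qquad E(x)=\Psi(x)-x.
\tag{1.1}
\]
We write $e(t)=e^{2\pi it}$, $\varphi_2(c)=c^2\prod_{p\mid c}(1-p^{-2})$, and
$S(m,n;c)=\sum_{z\bar z\equiv1\,(c)}e((mz+n\bar z)/c)$ for the Kloosterman sum.

\begin{theorem}\label{thm:clt}
Let
\[
V(H)=\frac4{\pi^2}\sum_{c\le H}\ \sum_{\substack{a\ge1\\(a,c)=1}}
\left(\frac{c\,S(a,a;c)}{a\,\varphi_2(c)}\right)^2 .
\tag{1.2}
\]
Then $V(H)\asymp\log H$ for $H\ge2$. Fix $\eta>0$, and let $h=h(X)$ satisfy
\[
H:=h/\sqrt X\longrightarrow\infty,\qquad h\le X^{7/12-\eta}.
\tag{1.3}
\]
Then, as $X\to\infty$,
\[
\frac1X\int_X^{2X}\frac{\bigl(\Psi(x+h)-\Psi(x)-h\bigr)^2}{x}\,dx
=V(H)+O\bigl((\log H)^{3/4}\bigr),
\tag{1.4}
\]
and for each real $\nu$,
\[
\frac1X\meas\left\{x\in[X,2X]:
\frac{\Psi(x+h)-\Psi(x)-h}{\sqrt{xV(H)}}\ge\nu\right\}
\longrightarrow\frac1{\sqrt{2\pi}}\int_\nu^\infty e^{-t^2/2}\,dt.
\tag{1.5}
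\]
\end{theorem}

The assertions (1.4) and (1.5) are the case $k=2$, $(\alpha_1,\alpha_2)=(0,1)$, $(w_1,w_2)=(-1,1)$ of the following joint law.

\begin{theorem}\label{thm:joint}
Assume (1.3). Fix $0\le\alpha_1<\dots<\alpha_k$ and real numbers $w_1,\dots,w_k$, not all zero, with $\sum w_i=0$. For $x$ uniformly distributed in $[X,2X]$, let
\[
Z=\frac1{2\sqrt x}\sum_{i=1}^kw_iE(x+\alpha_ih),
\qquad
\Sigma=\frac{V(H)}8\sum_{i=1}^kw_i^2 .
\tag{1.6}
\]
Then $\E Z^2=\Sigma+O((\log H)^{3/4})$, and $Z/\sqrt\Sigma$ converges in distribution to a standard normal variable.
\end{theorem}

Under the Riemann hypothesis, the remainder in the prime number theorem divided by $\sqrt x$ has a limiting distribution in $\log x$; see~\cite{CG} for a discussion of the analogy with $E(x)$. The next statement shows that $|E(x)|/\sqrt x$ tends to infinity in measure, so it has no such distribution.

\begin{corollary}\label{cor:small}
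For every $\delta>0$,
\[
\limsup_{X\to\infty}\frac1X\meas\bigl\{x\in[X,2X]:|E(x)|\le\delta\sqrt{x\log x}\bigr\}\ll\sqrt\delta,
\tag{1.7}
\]
with an absolute implied constant.
\end{corollary}

Some condition like $H\to\infty$ is necessary, because consecutive norms near $x$ are about $2\sqrt x$ apart.
The exponent $7/12$ is a limit of our method, and we do not prove a limit law for longer intervals.
We also leave open whether $V(H)/\log H$ converges.

The proof first replaces the count by a trigonometric polynomial.
This step combines the smoothing argument of~\cite{Byk,SY} with Heath-Brown's fourth moment bound~\cite{HB}, which is applied to the same family of $L$-functions in~\cite{AR}.
The size of the coefficients is controlled by the second moment of Kloosterman sums, whose order was found by Jiang--Lau~\cite{JL}.
For the fourth moment we use Ji's truncation of numerators and count of denominators in zero-sum relations~\cite{Ji}, which follows Konyagin--Korolev~\cite{KK}.
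High moments are out of reach when $H$ is a power of $X$.
However, the variance is spread over about $\log H$ dyadic scales, and this allows a martingale argument of the kind familiar from lacunary series.

Below, $\mu$, $\varphi$ and $\tau$ are the M\"obius, Euler and divisor functions, and $\varepsilon>0$ is arbitrarily small.
Unless called absolute, implied constants may depend on $\varepsilon$, $\eta$, the $\alpha_i$, the $w_i$, and fixed auxiliary functions.

\section{Notation and Propositions}

We assume (1.3), take $X$ large, and write
\[
N=\sqrt X,\qquad \ell=\log H,\qquad
\mathcal E(y)=\frac{E(y^2)}{2y}.
\tag{2.1}
\]
Thus $H\le N^{1/6-2\eta}$. The classical bound $E(x)\ll x^{3/4}$ \cite[Theorem~10.5]{Iw} gives $\mathcal E(y)\ll y^{1/2}$.

The letter $\xi$ always denotes a nonzero rational number, written as $a/c$ with $c\ge1$ and $(a,c)=1$. Define
\[
B(\xi)=\frac{c\,S(a,a;c)}{2\pi i\,a\,\varphi_2(c)}.
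\tag{2.2}
\]
Then $B(-\xi)=\overline{B(\xi)}$ and $\sum_{c\le H}\sum_a|B(a/c)|^2=V(H)/8$. By Weil's bound,
\[
|B(a/c)|\ll\frac{\tau(c)}{|a|\sqrt c}.
\tag{2.3}
\]

Jiang--Lau~\cite[Corollary~4.1, with $z=1$ and $\nu=2$]{JL} proved that, for $C\ge1$,
\[
\sum_{c\le C}\frac{S(b,1;c)^2}{c}\ll C\quad(b\in\mathbb Z\setminus\{0\}),
\qquad
\sum_{c\le C}\frac{S(1,1;c)^2}{c}\gg C,
\tag{2.4}
\]
with absolute constants. We have $S(a,a;c)=S(a^2,1;c)$ for $(a,c)=1$, and $\varphi_2(c)\asymp c^2$. Hence, uniformly for $a\ne0$ and $C,t>0$,
\[
\sum_{\substack{C\le c\le2C\\(a,c)=1}}|B(a/c)|^2\ll\frac1{a^2},
\qquad
\sum_{t\le|\xi|\le2t}|B(\xi)|^2\ll1.
\tag{2.5}
\]
The second bound follows from the first by summing over $a$.
The first bound also gives $V(H)\ll\log H$, while the terms $a=1$, the lower bound in (2.4) and partial summation give $V(H)\gg\log H$.
This proves the first assertion of Theorem~\ref{thm:clt}.

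Define the finite symmetric set $\mathcal A$ and the real trigonometric polynomial $P$ by
\[
\mathcal A=\bigl\{a/c:\ 0<|a|\le\ell,\ \ e^{\sqrt\ell}<c\le H,\ \ (a,c)=1\bigr\},
\qquad
P(y)=\sum_{\xi\in\mathcal A}B(\xi)e(\xi y).
\tag{2.6}
\]
Every $\xi\in\mathcal A$ satisfies $1/H\le|\xi|\le1$. By (2.3) and (2.5),
\[
\sum_{\xi\in\mathcal A}|B(\xi)|^2=\frac{V(H)}8+O(\sqrt\ell),
\qquad
\sum_{\xi\in\mathcal A}|B(\xi)|\ll N^{1/10},
\qquad
\sum_{\xi\in\mathcal A}|\xi B(\xi)|\ll1.
\tag{2.7}
\]

\begin{proposition}\label{prop:approx}
Let $R=\mathcal E-P$ and fix $K\ge1$. Uniformly for real $|u|\le KH$,
\[
\frac1N\int_N^{2N}|R(y+u)-R(y)|^2\,dy\ll_K\sqrt\ell.
\tag{2.8}
\]
\end{proposition}

Fix a smooth probability density $\psi$ supported in $[-1,1]$, and let $U$ be a random variable such that $U/N^{3/4}$ has density $\psi$.

\begin{proposition}\label{prop:moments}
For $n=1,2$, let $G_n=\sum_{\xi\in\mathcal A}b_n(\xi)B(\xi)e(\xi U)$, where $|b_n(\xi)|\le1$ and $b_n(-\xi)=\overline{b_n(\xi)}$. Put
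$\langle G_m,G_n\rangle=\sum_{\xi\in\mathcal A}b_m(\xi)\overline{b_n(\xi)}|B(\xi)|^2$.
Then, uniformly in $b_1$ and $b_2$,
\[
\begin{aligned}
\E\,G_1G_2&=\langle G_1,G_2\rangle+O(\ell^{-10}),\\
\E\,G_1^2G_2^2&=\langle G_1,G_1\rangle\langle G_2,G_2\rangle+2\langle G_1,G_2\rangle^2+O(\ell^{-10}).
\end{aligned}
\tag{2.9}
\]
\end{proposition}

We now set up the martingale. For a continuous function $f$ and $j\ge0$, let
\[
A_jf(t)=\frac1{2^{j+1}}\int_{-2^j}^{2^j}f(t+v)\,dv,
\qquad
\nabla_jf(t)=\frac{A_jf(t+2^j)-A_jf(t-2^j)}2.
\tag{2.10}
\]
Put $J=\lceil\log_2H\rceil$. Let $x$ be uniform in $[X,2X]$, let $\omega_0,\dots,\omega_{J-1}$ be uniform random signs, and take these variables and $U$ to be independent. Define
\[
\begin{gathered}
y=\sqrt x,\qquad Y_J=y+U,\qquad Y_j=Y_{j+1}+2^j\omega_j\quad(0\le j<J),\\
s_i(t)=\sqrt{t^2+\alpha_ih}-t,\qquad
G(t)=\sum_{i=1}^kw_iP\bigl(t+s_i(y)\bigr),\qquad
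g_j=\nabla_jG(Y_{j+1}).
\end{gathered}
\tag{2.11}
\]
The shifts $s_i(y)$ in $G$ are random but do not depend on $t$.

\begin{proposition}\label{prop:variation}
With $\Sigma$ as in (1.6),
\[
\E\Bigl(\sum_{0\le j<J}g_j^2-\Sigma\Bigr)^2\ll\ell,
\qquad
\sum_{0\le j<J}\E\,g_j^4\ll\ell,
\qquad
\E\bigl(A_JG(Y_J)\bigr)^2\ll1.
\tag{2.12}
\]
\end{proposition}

\section{Proof of Proposition 2.1}

For $n\ge3$, let $\rho_q(n)$ be the number of roots of $z^2-nz+1$ modulo $q$. Equivalently, it is the number of square roots of $n^2-4$ modulo $4q$, counted modulo $2q$. Zagier's $L$-function of the discriminant $n^2-4$ is
\[
\mathcal L_n(s)=\frac{\zeta(2s)}{\zeta(s)}\sum_{q\ge1}\frac{\rho_q(n)}{q^s}
=\sum_{q\ge1}\frac{\lambda_q(n)}{q^s}\qquad(\operatorname{Re}s>1).
\tag{3.1}
\]
We use two known facts; see \cite[Section~2]{SY}. First, if $n^2-4=Df^2$ with $D$ a fundamental discriminant, then $D>1$ and
\[
\mathcal L_n(s)=L(s,\chi_D)\sum_{d\mid f}\frac{\mu(d)\chi_D(d)}{d^s}\sum_{m\mid f/d}m^{1-2s}.
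\tag{3.2}
\]
So $\mathcal L_n$ is entire, and the finite sum in (3.2) is $O(n^\varepsilon)$ for $\operatorname{Re}s\ge1/2$. In particular, $\beta(n):=\mathcal L_n(1)\ll n^\varepsilon$. Second, the Kuznetsov--Bykovskii formula states that, for $y\ge1$,
\[
\Psi(y^2)=2\sum_{3\le n\le y+1/y}\sqrt{n^2-4}\,\beta(n).
\tag{3.3}
\]

Fix a smooth function $\phi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put
\[
T=N^{5/6},\qquad
\beta_T(n)=\sum_{q\ge1}\frac{\lambda_q(n)}q\,\phi\Bigl(\frac qT\Bigr).
\tag{3.4}
\]

\begin{lemma}\label{lem:smooth}
We have $\sum_{3\le n\le3N}|\beta(n)-\beta_T(n)|^2\ll N^{2/3+\varepsilon}$.
\end{lemma}

\begin{proof}
Heath-Brown~\cite[Theorem~2]{HB} proved that
\[
\sum_{\chi}|L(\tfrac12+it,\chi)|^4\ll\bigl(Q(1+|t|)\bigr)^{1+\varepsilon},
\tag{3.5}
\]
where $\chi$ runs over the primitive quadratic characters of conductor at most $Q$.
If $n^2-4=Df^2$, then $(n+f\sqrt D)/2$ is a unit of norm one that exceeds $1$.
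Such units are the powers of a single unit, which is at least $(3+\sqrt5)/2$.
Each $D$ therefore arises from $O(\log N)$ values of $n\le3N$.
By Cauchy--Schwarz, (3.2), and (3.5) with $Q=9N^2$,
\[
\sum_{3\le n\le3N}|\mathcal L_n(\tfrac12+it)|^2
\ll N^{1/2}\Bigl(\sum_{3\le n\le3N}|\mathcal L_n(\tfrac12+it)|^4\Bigr)^{1/2}
\ll N^{3/2+\varepsilon}(1+|t|).
\tag{3.6}
\]

The Mellin transform $\widetilde\phi$ decays rapidly in vertical strips, and its only pole is a simple one at $0$ with residue $1$. Mellin inversion and a shift of contour give
\[
\beta_T(n)-\beta(n)=\frac1{2\pi i}\int_{(-1/2)}\mathcal L_n(1+s)\widetilde\phi(s)T^s\,ds.
\tag{3.7}
\]
By Minkowski's inequality and (3.6), the sum in the lemma is $O(N^{3/2+\varepsilon}/T)$.
\end{proof}

The next lemma is a smoothed form of the Fourier expansion found in~\cite{BLS}.

\begin{lemma}\label{lem:fourier}
There are real numbers $\kappa(c)\ll1$, with $\kappa(c)=1+O(\sqrt{c/T})$ and with $\kappa(c)=0$ for $c>2T$, such that
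\[
\beta_T(n)=\sum_{c\ge1}\ \sum_{\substack{a\bmod c\\(a,c)=1}}
\kappa(c)\frac{S(a,a;c)}{\varphi_2(c)}\,e\Bigl(\frac{an}c\Bigr).
\tag{3.8}
\]
\end{lemma}

\begin{proof}
The number $\rho_q(n)$ counts the units $z$ modulo $q$ with $z+\bar z\equiv n$. Hence
\[
\rho_q(n)=\frac1q\sum_{b\bmod q}S(b,b;q)\,e\Bigl(\frac{bn}q\Bigr).
\tag{3.9}
\]
Write $b/q=a/c$ in lowest terms, so that $q=cf$ and $b=af$. Then
\[
\frac{S(af,af;cf)}{cf}
=\frac{\varphi(cf)}{\varphi(c)}\,\frac{S(a,a;c)}{cf}
=\frac{S(a,a;c)}c\sum_{\substack{d\mid f\\(d,c)=1}}\frac{\mu(d)}d.
\tag{3.10}
\]
The Dirichlet series in $f$ of the last sum is $\zeta(s)\sum_{(d,c)=1}\mu(d)d^{-1-s}$.
After multiplication by $\zeta(2s)/\zeta(s)$, we find that the coefficient of $e(an/c)$ in $\lambda_q(n)$ is
\[
S(a,a;c)\sum_{\substack{d,m\ge1:\ cdm^2=q\\(d,c)=1}}\frac{\mu(d)}{cd}.
\tag{3.11}
\]
This gives (3.8) with
\[
\kappa(c)=\frac{\varphi_2(c)}{c^2}\sum_{\substack{d,m\ge1\\(d,c)=1}}
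\frac{\mu(d)}{d^2m^2}\,\phi\Bigl(\frac{cdm^2}T\Bigr).
\tag{3.12}
\]
If $\phi$ is replaced by $1$, the right-hand side equals $1$ by the Euler product. The stated properties follow, since $\sum_{dm^2>t}(dm)^{-2}\ll t^{-1/2}$ for $t>0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:approx}]
All mean squares below are taken over $y\in[N,2N]$, and constants may depend on $K$. For $u<0$, a sum over $y<n\le y+u$ means the negative of the sum over $y+u<n\le y$.

Let
\[
\widetilde E(y)=2\sum_{3\le n\le y}\sqrt{n^2-4}\,\beta(n)-y^2 .
\]
By (3.3), $\widetilde E(y)=E(y^2)$ unless $(y,y+1/y]$ contains an integer. In that case the two differ by $O(y^{1+\varepsilon})$.
Thus $\widetilde E(y)\ll y^{3/2}$, and replacing $\mathcal E$ by $\widetilde E(y)/(2y)$ at $y$ and at $y+u$ causes an error of mean square $O(N^{\varepsilon-1})$.
Since $\sqrt{n^2-4}=y+O(H)$ for $n$ between $y$ and $y+u$,
\[
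\frac{\widetilde E(y+u)}{2(y+u)}-\frac{\widetilde E(y)}{2y}
=\sum_{y<n\le y+u}\beta(n)-u+O\bigl(H^2N^{\varepsilon-1}+HN^{-1/2}\bigr).
\tag{3.13}
\]
The error term is $O(1)$. By Cauchy--Schwarz and Lemma~\ref{lem:smooth}, replacing $\beta$ by $\beta_T$ causes an error of mean square
\[
\ll\frac{H^2}N\,N^{2/3+\varepsilon}\ll N^{\varepsilon-4\eta}\ll1.
\tag{3.14}
\]

For rational $\alpha$, the function $y\mapsto\sum_{y<n\le y+u}e(\alpha n)$ is periodic. Its Fourier series is
$\sum_{\zeta\in\alpha+\mathbb Z}e(\zeta y)\int_0^ue(\zeta t)\,dt$.
Lemma~\ref{lem:fourier} therefore gives the following identity in $L^2[N,2N]$:
\[
\sum_{y<n\le y+u}\beta_T(n)-u
=(\kappa(1)-1)u+\sum_{\xi}\kappa(c)B(\xi)\bigl(e(\xi u)-1\bigr)e(\xi y).
\tag{3.15}
\]
The first term on the right is $O(HT^{-1/2})=O(1)$. After subtracting $P(y+u)-P(y)$, it remains to bound the mean square of $\sum_\xi r(\xi)e(\xi y)$, where
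\[
r(\xi)=\bigl(\kappa(c)-\mathbf 1_{\mathcal A}(\xi)\bigr)B(\xi)\bigl(e(\xi u)-1\bigr).
\tag{3.16}
\]

Distinct fractions with denominators at most $C$ differ by at least $C^{-2}$. By the mean value theorem of Montgomery--Vaughan~\cite{MV}, any set $\mathcal B$ of such fractions satisfies
\[
\frac1N\int_N^{2N}\Bigl|\sum_{\xi\in\mathcal B}r(\xi)e(\xi y)\Bigr|^2dy
\ll\Bigl(1+\frac{C^2}N\Bigr)\sum_{\xi\in\mathcal B}|r(\xi)|^2.
\tag{3.17}
\]
Moreover, (2.5) gives
\[
\sum_{C\le c\le2C}\sum_a|r(a/c)|^2
\ll\sum_{a\ge1}\frac1{a^2}\min\Bigl(1,\frac{a^2H^2}{C^2}\Bigr)
\ll\min\Bigl(1,\frac HC\Bigr).
\tag{3.18}
\]

For $\sqrt N\le C\le2T$, the block $C<c\le2C$ thus has mean square $O(CH/N)$. Adding the $L^2$ norms of the dyadic blocks, we see that all $c>\sqrt N$ together have mean square $O(TH/N)=O(1)$.

For $c\le\sqrt N$, we apply (3.17) once and divide $\sum|r(\xi)|^2$ into four parts.
The terms with $c>H$ contribute $O(1)$ by (3.18).
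The terms with $c\le e^{\sqrt\ell}$ contribute $O(\sqrt\ell)$, also by (3.18).
The terms with $c\le H$ and $|a|>\ell$ contribute $O(\ell\sum_{a>\ell}a^{-2})=O(1)$ by (2.5).
Finally, $|\kappa(c)-1|^2\ll H/T$ on $\mathcal A$, so $\mathcal A$ contributes $O(\ell H/T)=O(1)$.
This proves (2.8).
\end{proof}

\section{Proof of Proposition 2.2}

The following count is proved for squarefree denominators in \cite[Lemma~4.2]{Ji}, by the method of~\cite{KK}. We need arbitrary denominators, and we give the argument in that generality.

\begin{lemma}\label{lem:count}
Let $a_1,\dots,a_4$ be nonzero integers and let $Q\ge1$. The number of quadruples of positive integers $(c_1,\dots,c_4)$ with $c_1c_2c_3c_4\le Q$, $(a_i,c_i)=1$, and
\[
\sum_{i=1}^4\frac{a_i}{c_i}=0,
\qquad
\frac{a_i}{c_i}+\frac{a_j}{c_j}\ne0\quad(i\ne j)
\tag{4.1}
\]
is $O(Q^{11/24+\varepsilon})$, uniformly in the $a_i$.
\end{lemma}

\begin{proof}
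Each $c_i$ is the reduced denominator of the sum of the other three fractions, so it divides the least common multiple of the other three denominators. Consequently
\[
c_i\ \Big|\ \prod_{j\ne i}(c_i,c_j),
\tag{4.2}
\]
and no prime divides $\Pi=c_1c_2c_3c_4$ exactly once. We may therefore write $\Pi=r^3v^2$ with $r$ squarefree.

The number of values $\Pi\le Q$ with $r>Q^{1/12}$ is at most
\[
\sum_{r>Q^{1/12}}Q^{1/2}r^{-3/2}\ll Q^{11/24}.
\]
Each of them has $O(Q^\varepsilon)$ factorizations into four factors, so this case is acceptable.

Now suppose that $r\le Q^{1/12}$. The largest denominator $c_i$ is at least $\Pi^{1/4}$, so by (4.2) there is $j\ne i$ with $d=(c_i,c_j)\ge\Pi^{1/12}$.
As $d^2\mid r(rv)^2$ and $r$ is squarefree, $d$ divides $rv$. Hence
\[
\Pi/d^2=rm^2\le Q^{5/6}
\tag{4.3}
\]
for an integer $m$. The number of possible pairs $(r,m)$ is at most $\sum_{r\le Q^{1/12}}Q^{5/12}r^{-1/2}\ll Q^{11/24}$.
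Given $i,j,r,m$, there are $O(Q^\varepsilon)$ choices for $c_i'=c_i/d$, $c_j'=c_j/d$ and the other two denominators, because their product is $rm^2$.
These choices determine $d$ through
\[
\frac1d\Bigl(\frac{a_i}{c_i'}+\frac{a_j}{c_j'}\Bigr)=-\sum_{n\ne i,j}\frac{a_n}{c_n},
\tag{4.4}
\]
in which the bracket is nonzero by (4.1).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:moments}]
Expand the products into sums over pairs or quadruples of frequencies in $\mathcal A$.
If the sum $\zeta$ of the frequencies is nonzero, then $|\zeta|\ge H^{-4}\ge N^{-2/3}$.
Hence $N^{3/4}|\zeta|\ge N^{1/12}$, and the smoothness of $\psi$ gives $\E\,e(\zeta U)\ll N^{-10}$.
By (2.7), all such terms together contribute $O(N^{-9})$.
This proves the first formula in (2.9), and reduces the second to the quadruples with sum zero.

Put $C_0=e^{\sqrt\ell}$, and consider first the zero-sum quadruples in which no two entries are opposite.
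By (2.3), each contributes $O(|a_1a_2a_3a_4|^{-1}\Pi^{-1/2+\varepsilon})$, where $\Pi=c_1c_2c_3c_4>C_0^4$.
Applying Lemma~\ref{lem:count} in dyadic ranges of $\Pi$, we bound their total by
\[
\Bigl(\sum_{0<|a|\le\ell}\frac1{|a|}\Bigr)^4\sum_{n:\,2^n>C_0^4}2^{n(-1/24+2\varepsilon)}
\ll(\log\ell)^4C_0^{-1/7}\ll\ell^{-10}.
\tag{4.5}
\]

If two entries of a zero-sum quadruple are opposite, then so are the other two.
The three ways of pairing the four positions give the main terms in (2.9).
A quadruple compatible with more than one pairing has all its entries in some set $\{\xi,-\xi\}$. The error from counting these more than once is therefore
\[
\ll\sum_{\xi\in\mathcal A}|B(\xi)|^4
\ll\sum_{c>C_0}\frac{\tau(c)^4}{c^2}\ll C_0^{-1/2}\ll\ell^{-10}.
\tag{4.6}
\]
The proposition follows.
\end{proof}

\section{Proof of Proposition 2.3}

The operators $A_j$ and $\nabla_j$ multiply $e(\xi t)$ by
\[
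\theta_j(\xi)=\frac{\sin(2^{j+1}\pi\xi)}{2^{j+1}\pi\xi}
\qquad\text{and}\qquad
m_j(\xi)=i\sin(2^{j+1}\pi\xi)\,\theta_j(\xi),
\tag{5.1}
\]
respectively. Since $\theta_{j+1}(\xi)=\cos(2^{j+1}\pi\xi)\theta_j(\xi)$, we have
\[
|m_j(\xi)|^2=\theta_j(\xi)^2-\theta_{j+1}(\xi)^2,
\qquad
|m_j(\xi)|\ll\min\bigl(2^j|\xi|,\ (2^j|\xi|)^{-1}\bigr).
\tag{5.2}
\]
We split into the ranges $|\xi|\asymp2^{-n}$ and use (2.5), recalling that $1/H\le|\xi|\le1$ on $\mathcal A$ and that $2^J\ge H$. This gives
\[
\sum_{\xi\in\mathcal A}|m_j(\xi)m_{j'}(\xi)||B(\xi)|^2
\ll\sum_{n\in\mathbb Z}2^{-|n-j|-|n-j'|}\ll2^{-|j-j'|/2}
\tag{5.3}
\]
and
\[
\sum_{\xi\in\mathcal A}\bigl(1-\theta_0(\xi)^2+\theta_J(\xi)^2\bigr)|B(\xi)|^2
\ll\sum_{\xi\in\mathcal A}\Bigl(\xi^2+\frac1{H^2\xi^2}\Bigr)|B(\xi)|^2\ll1.
\tag{5.4}
\]

\begin{lemma}\label{lem:cross}
Let $\mathcal C(t)=\sum_{\xi\in\mathcal A}|B(\xi)|^2e(\xi t)$. For $i\ne i'$,
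\[
\E\,\bigl|\mathcal C\bigl(s_i(y)-s_{i'}(y)\bigr)\bigr|^2\ll\ell.
\tag{5.5}
\]
\end{lemma}

\begin{proof}
The difference $s_i(y)-s_{i'}(y)$ equals $\sqrt{x+\alpha_ih}-\sqrt{x+\alpha_{i'}h}$.
On $[X,2X]$, this function of $x$ is $O(H)$, and its derivative has constant sign and order of magnitude $H/X$.
So the difference has a density that is $O(1/H)$ and is supported in $[-KH,KH]$ for a fixed $K$.

Choose an integrable function $\Phi\ge\mathbf 1_{[-K,K]}$ whose Fourier transform is supported in $[-1,1]$. The left-hand side of (5.5) is
\[
\ll\frac1H\int_{\mathbb R}\Phi(t/H)|\mathcal C(t)|^2\,dt
\ll\sum_{\substack{\xi,\xi'\in\mathcal A\\|\xi-\xi'|\le1/H}}|B(\xi)|^2|B(\xi')|^2 .
\tag{5.6}
\]
Since $|\xi|,|\xi'|\ge1/H$, the condition $|\xi-\xi'|\le1/H$ forces $|\xi|/2\le|\xi'|\le2|\xi|$.
The sum over $\xi'$ is therefore $O(1)$ by (2.5), and the sum over $\xi$ is $O(\ell)$ by (2.7).
\end{proof}

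\begin{proof}[Proof of Proposition~\ref{prop:variation}]
Condition on $x$ and on all the signs, and write $\E_U$ for the remaining expectation.
Put $\Lambda(\xi)=\sum_iw_ie(\xi s_i(y))$. Then
\[
g_j=\sum_{\xi\in\mathcal A}\Lambda(\xi)m_j(\xi)\,e\bigl(\xi(Y_{j+1}-U)\bigr)\,B(\xi)e(\xi U).
\tag{5.7}
\]
Here $Y_{j+1}-U$ does not depend on $U$, and $\Lambda m_j$ is bounded. So Proposition~\ref{prop:moments} applies to the $g_j$ after division by a constant.
By (5.3), $\langle g_j,g_{j'}\rangle\ll2^{-|j-j'|/2}$. In particular,
\[
v_j:=\langle g_j,g_j\rangle=\sum_{\xi\in\mathcal A}|\Lambda(\xi)m_j(\xi)B(\xi)|^2\ll1.
\]
Now (2.9) gives $\E_U\,g_j^4\ll1$. As $J\ll\ell$, this proves the second bound in (2.12). It also gives
\[
\E_U\Bigl(\sum_{j<J}g_j^2-\sum_{j<J}v_j\Bigr)^2
=2\sum_{j,j'<J}\langle g_j,g_{j'}\rangle^2+O(J^2\ell^{-10})\ll\ell.
\tag{5.8}
\]

The sum of the $v_j$ telescopes by (5.2). Using (5.4) and then (2.7), we obtain
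\[
\begin{aligned}
\sum_{j<J}v_j
&=\sum_{\xi\in\mathcal A}|\Lambda(\xi)B(\xi)|^2+O(1)\\
&=\Sigma+\sum_{i\ne i'}w_iw_{i'}\,\mathcal C\bigl(s_i(y)-s_{i'}(y)\bigr)+O(\sqrt\ell).
\end{aligned}
\tag{5.9}
\]
Together with (5.8) and Lemma~\ref{lem:cross}, this proves the first bound in (2.12). Finally, (2.9) and (5.4) give
\[
\E_U\bigl(A_JG(Y_J)\bigr)^2
=\sum_{\xi\in\mathcal A}|\Lambda(\xi)\theta_J(\xi)B(\xi)|^2+O(1)\ll1,
\tag{5.10}
\]
which is the third bound.
\end{proof}

\section{Proof of the Central Limit Theorem}

We use the following form of the martingale central limit theorem; see \cite[Corollary~3.1 and the remarks following it]{HH}.
Consider a triangular array of martingale differences.
If the sum of the conditional variances tends to $1$ in probability, and the sum of the fourth moments tends to $0$, then the row sums converge in distribution to a standard normal variable.

\begin{proof}[Proof of Theorem~\ref{thm:joint}]
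Write $\|\cdot\|_2$ for the $L^2$ norm of a random variable, and put
\[
y_i=y+s_i(y)=\sqrt{x+\alpha_ih},
\qquad
F(t)=\sum_{i=1}^kw_iP\bigl(t+s_i(t)\bigr).
\tag{6.1}
\]

We first compare $Z$ with $F(y)$. Since $\mathcal E(y_i)\ll N^{1/2}$, we have
\[
\frac{E(x+\alpha_ih)}{2y}=\frac{y_i}y\,\mathcal E(y_i)=\mathcal E(y_i)+O(HN^{-1/2}).
\]
The condition $\sum w_i=0$ then gives
\[
Z-F(y)=\sum_{i=1}^kw_i\bigl(R(y_i)-R(y)\bigr)+O(1).
\tag{6.2}
\]
Let $K=1+\alpha_k$, so that $0\le s_i(y)\le KH$, and set
\[
M(t)=\frac1H\int_{-KH}^{KH}|R(t+u)-R(t)|^2\,du .
\]
Comparing both $R(y)$ and $R(y_i)$ with $R(y+v)$, and averaging over $0\le v\le H$, we obtain
\[
|R(y_i)-R(y)|^2\le2M(y)+2M(y_i).
\tag{6.3}
\]
The variables $y$ and $y_i$ lie in $[N,2N]$ and have densities $O(1/N)$. Proposition~\ref{prop:approx} therefore yields
\[
\|Z-F(y)\|_2\ll\ell^{1/4}.
\tag{6.4}
\]

Next we replace $y$ by $Y_0$. The density of $y$ is $2t/X$ on $[N,\sqrt2N]$, and its total variation on $\mathbb R$ is $O(1/N)$.
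The displacement $Y_0-y$ is independent of $y$ and is $O(N^{3/4})$.
Hence the laws of $y$ and $Y_0$ are at total variation distance $O(N^{-1/4})$, and so are the laws of $F(y)$ and $F(Y_0)$.
Since $F\ll N^{1/10}$ by (2.7), it also follows that
\[
\E F(y)^2=\E F(Y_0)^2+O(N^{-1/20}).
\tag{6.5}
\]

For $t\asymp N$ we have $s_i'(t)\ll H/N$, so $s_i(Y_0)-s_i(y)\ll HN^{-1/4}\ll1$.
The derivative of $P$ is bounded, by (2.7). Consequently
\[
F(Y_0)=G(Y_0)+O(1)=A_0G(Y_0)+O(1).
\tag{6.6}
\]
The definitions (2.10) imply $A_jf(t\pm2^j)=A_{j+1}f(t)\pm\nabla_jf(t)$. Thus
\[
A_jG(Y_j)=A_{j+1}G(Y_{j+1})+\omega_jg_j\qquad(0\le j<J).
\tag{6.7}
\]
Summing over $j$ and using the third bound in (2.12), we get
\[
\|F(Y_0)-W\|_2\ll1,
\qquad\text{where}\quad
W=\sum_{0\le j<J}\omega_jg_j .
\tag{6.8}
\]

The variable $g_j$ is determined by $x$, $U$ and $\omega_{j+1},\dots,\omega_{J-1}$, and $\omega_j$ is independent of these.
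Taken in the order $j=J-1,\dots,0$, the terms $\omega_jg_j$ are therefore martingale differences with conditional variances $g_j^2$.
Since $\Sigma\asymp\ell$, Proposition~\ref{prop:variation} gives
\[
\E\Bigl(\frac1\Sigma\sum_{j<J}g_j^2-1\Bigr)^2\ll\frac1\ell,
\qquad
\frac1{\Sigma^2}\sum_{j<J}\E\,g_j^4\ll\frac1\ell.
\tag{6.9}
\]
Hence $W/\sqrt\Sigma$ converges in distribution to a standard normal variable.
By (6.8), the total variation bound, and (6.4), the same holds in turn for $F(Y_0)/\sqrt\Sigma$, $F(y)/\sqrt\Sigma$ and $Z/\sqrt\Sigma$.

Finally, $\E W^2=\E\sum_jg_j^2=\Sigma+O(\sqrt\ell)$.
By (6.8), (6.5) and (6.4), we have $\|Z\|_2=\sqrt\Sigma+O(\ell^{1/4})$, and so $\E Z^2=\Sigma+O(\ell^{3/4})$.
This proves Theorem~\ref{thm:joint}, and with it Theorem~\ref{thm:clt}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:small}]
Let $\mathcal S$ be the set in (1.7). Divide $[X,2X]$ into $\lfloor X^{9/20}\rfloor$ intervals $I$ of equal length $h_0\sim X^{11/20}$. By Cauchy--Schwarz,
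\[
\frac{h_0}X(\meas\mathcal S)^2
\le\sum_I\bigl(\meas(\mathcal S\cap I)\bigr)^2
\le2\int_0^{h_0}\meas\{x:x,x+h\in\mathcal S\}\,dh.
\tag{6.10}
\]
The range $h<h_0/\log X$ contributes $o(Xh_0)$ to the integral.
In the remaining range we have $V(H)\gg\log X$, so $x,x+h\in\mathcal S$ implies $|E(x+h)-E(x)|\ll\delta\sqrt{xV(H)}$.
Since (1.5) holds for every choice of $h(X)$ in this range, it holds uniformly there.
The integrand is therefore $\ll(\delta+o(1))X$, and (6.10) gives $(\meas\mathcal S/X)^2\ll\delta+o(1)$.
\end{proof}

\section{Comparison with Primes and Random Surfaces}

The interval $(x,x+h]$ corresponds to about $H$ traces, and each trace enters (3.3) with weight of order $\sqrt X$.
If the numbers $\beta(n)$ behaved like independent variables, the variance of the count would be of order $XH$.
Theorem~\ref{thm:clt} shows that its true order is $X\log H$.
This is nevertheless much larger than the value $h\log(X/h)$ conjectured for primes~\cite{GM} and the value $2h\log X$ for random surfaces of large genus~\cite{R26}.

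Theorem~\ref{thm:joint} also describes neighbouring intervals. Let $Z_0,\dots,Z_m$ be independent standard normal variables. By the Cram\'er--Wold theorem, under (1.3),
\[
\left(\frac{\Psi(x+ih)-\Psi(x+(i-1)h)-h}{\sqrt{xV(H)}}\right)_{1\le i\le m}
\xrightarrow{\ \mathrm d\ }
\left(\frac{Z_i-Z_{i-1}}{\sqrt2}\right)_{1\le i\le m}.
\tag{7.1}
\]
In the limit, adjacent intervals have correlation $-1/2$, and non-adjacent ones are independent.

Keeping only the diagonal terms in the spectral expansion of $E(x)$ and using Weyl's law suggests that $V(H)\sim\frac23\log H$. This is only a heuristic.
By (1.2), it is a statement about the second moment of Kloosterman sums over their moduli, of the same type as the conjecture of Li--Sarnak discussed in \cite[Section~4.4]{JL}.

\section{Statement on the Use of AI}

This paper, including its proofs, was written by an AI system. It has not been checked by a human referee.

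\end{document}
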